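\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\f}{\mathcal F}
\newcommand{\g}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cost}{\operatorname{C}}
\newcommand{\W}{\operatorname{W}}
\newcommand{\up}[1]{\langle #1\rangle}

\title{An asymptotically sharp form of a conjecture of Talagrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

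\begin{document}

\begin{abstract}
Talagrand conjectured, and OpenAI recently proved, that the fractional
expectation-threshold $q_f(\f)$ of an increasing family $\f$ is at most a
constant $L$ times its expectation-threshold $q(\f)$. We show that $L$ can be
replaced by $1+\eps$, for any $\eps>0$, at the price of a constant factor in
the cost of the cover. More precisely, a fractional cover by sets of size at
most $r$ can be rounded \emph{with no change in $p$}, the cost growing by a
factor $\exp[O(r\log\log r/\log r)]$. An example shows that a factor
$\exp[\Omega(\sqrt r)]$ can be necessary. As an application we prove that
$q_f(\f)\le 8q(\f)$ for every $\f$, improving the constant $34$ of Fischer and
Person.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $V$ be a nonempty finite set and $\f\sub 2^V$ an increasing family other
than $\emptyset$ and $2^V$. For $\g\sub 2^V$, let $\up\g$ be the family of
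subsets of $V$ that contain a member of $\g$. Following
Talagrand~\cite{Talagrand}, call $\f$ \emph{$p$-small} if $\f\sub\up\g$ for
some $\g$ with $\sum_{S\in\g}p^{|S|}\le 1/2$, and \emph{weakly $p$-small} if
some $\gl:2^V\to\RR^+$ ($=[0,\infty)$) satisfies
\begin{equation}\label{frac1}
\sum_{S\sub U}\gl_S\ge 1\quad\text{for all } U\in\f
\end{equation}
and
\begin{equation}\label{frac2}
\sum_S\gl_Sp^{|S|}\le 1/2.
\end{equation}
The largest $p\in[0,1]$ with the first property is the
\emph{expectation-threshold} $q(\f)$, and the largest with the second is the
\emph{fractional expectation-threshold} $q_f(\f)$. Clearly $q(\f)\le q_f(\f)$.
Both are lower bounds on the threshold at which a $p$-random subset of $V$
becomes likely to lie in $\f$. Both are also within a logarithmic factor of
that threshold: this was shown for $q_f$ by Frankston, Kahn, Narayanan and
Park~\cite{FKNP}, and for $q$ by Park and Pham~\cite{PP}.

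Our subject is the loss incurred in passing from $\gl$ to $\g$, about which
Talagrand made the following conjecture \cite[Conjecture~6.3]{Talagrand}, now a
theorem.

\begin{conjecture}\label{Tal}
There is a universal $L$ such that $q_f(\f)\le Lq(\f)$ for all $\f$.
\end{conjecture}

Talagrand settled the case in which $\gl$ is supported on singletons, and
proposed two further test cases. DeMarco and Kahn~\cite{DK} treated the first
(cliques), and Frankston, Kahn and Park~\cite{FKP} the second ($\gl$ supported
on pairs). Supports consisting of sets of size at most $r$ were handled by
Dubroff, Kahn and Park~\cite{DKP} and, with $L=O(\log r)$, by
Pham~\cite{Pham}. General bounds with slowly growing $L$ are due to
Park~\cite{Park} and to Fang and Wang~\cite{FW}. The conjecture was proved by
OpenAI~\cite{OAI}, with $L=25\cdot512^4$. Fischer and Person~\cite{FP2} refined
that proof to give $L=34$, and showed that $L$ must be at least $6/5$.

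Replacing $p$ by $p/L$ discounts a set of size $r$ by $L^r$, so these theorems
bound the integrality gap at a fixed $p$ by an exponential in the size of the
sets used. Our main result says that the gap is subexponential. With all
logarithms natural, set
\[
r_0=\lceil \exp(10^4)\rceil,\qquad
\delta(r)=\frac{12\log\log r}{\log r},\qquad
g(r)=\begin{cases} e^{r\delta(r)}&\text{if } r\ge r_0,\\
g(r_0)&\text{if } r<r_0.\end{cases}
\]

\begin{theorem}\label{MT}
For any $V$, $p\in(0,1]$ and $\gl:2^V\to\RR^+$, there is a $\g\sub2^V$ such
that $\up\g$ contains every $U$ with $\sum_{S\sub U}\gl_S\ge1$, and
\[
\sum_{S\in\g}p^{|S|}\le\sum_S g(|S|)\,\gl_S\,p^{|S|}.
\]
\end{theorem}

So there are two senses in which Conjecture~\ref{Tal} holds with $L$
arbitrarily close to $1$.

\begin{cor}\label{Cor}
Suppose $\gl$ satisfies \eqref{frac1}.

\textup{(a)} For each $\eps>0$ there is a $\gamma>0$, depending only on $\eps$,
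such that if $\sum_S\gl_Sp^{|S|}\le\gamma$ then $\f$ is $(p/(1+\eps))$-small.

\textup{(b)} If $\gl$ satisfies \eqref{frac2} and is supported on sets of size
at least $r\ge r_0$, then $\f$ is $(p/L)$-small with
$L=e^{\delta(r)}=1+O(\log\log r/\log r)$.
\end{cor}

\noindent
(For (a), apply Theorem~\ref{MT} at $p/(1+\eps)$, taking
$1/(2\gamma)=\sup_m g(m)(1+\eps)^{-m}$, which is finite. For (b), apply it at
$p/L$ and use $g(m)\le L^m$ for $m\ge r$.)

Combined with a lemma from \cite{FW}, Theorem~\ref{MT} also improves the
constant in Conjecture~\ref{Tal} itself.

\begin{theorem}\label{eight}
For every $\f$, $\;q_f(\f)\le 8q(\f)$.
\end{theorem}

One might hope that Theorem~\ref{MT} holds with $g$ bounded, or at least
polynomial. It does not.

\begin{theorem}\label{lower}
Let $h$ be a positive integer and $r=2h(h+2)$. There are $V$, $p$, $\f$ and a
$\gl$ supported on $r$-sets such that \eqref{frac1} holds and
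$\sum_S\gl_Sp^{|S|}=2^{3-h}$, but $\f$ is not $p$-small.
\end{theorem}

\noindent
Thus any nondecreasing function that can replace $g$ is at least
$\exp[\Omega(\sqrt r)]$, and Corollary~\ref{Cor}(a) is false for $\eps=0$.
Since this $\f$ is weakly $(2^{(h-4)/r}p)$-small, the $L$ of
Corollary~\ref{Cor}(b) must be at least $1+\Omega(r^{-1/2})$.

We have not determined the growth rate of the best $g$, nor the best $L$ in
Conjecture~\ref{Tal}. Concerning the latter, \cite[Remark~1.4]{FP2} reports
computer-assisted bounds of roughly $1.305$ and $3.698$, which are described
there as unverified.

The proof of Theorem~\ref{MT} uses neither the theorem of \cite{OAI} nor the
selector process estimates behind it, so it is also a new proof of
Conjecture~\ref{Tal}. Its main ingredient, Theorem~\ref{key}, is stated in
Section~\ref{Orient}. Section~\ref{Deduce} derives Theorems~\ref{MT}
and~\ref{eight} from it, Section~\ref{Main} proves it, and
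Section~\ref{Example} gives the example for Theorem~\ref{lower}.

\section{Orientation}\label{Orient}

Fix $V$ and $p\in(0,1]$. As in \cite{FKP}, the \emph{cost} of $\g\sub 2^V$ is
$\Cost(\g)=\sum_{S\in\g}p^{|S|}$, we say $\g$ \emph{covers} $\B$ if
$\B\sub\up\g$, and $\Cost^*(\B)$ is the least cost of a cover of $\B$. Note
that $\Cost^*$ is monotone and subadditive.

A \emph{weighting} is a function $\gl:2^V\to\RR^+$. Its \emph{edges} are the
sets $S$ with $\gl_S>0$. We write
\[
\gl[U]=\sum_{S\sub U}\gl_S,\qquad \up\gl=\{U\sub V:\gl[U]\ge1\},
\]
\[
\|\gl\|_x=\sum_S\gl_Sx^{|S|},\qquad \W(\gl)=\sum_Sg(|S|)\gl_Sp^{|S|},
\]
and call $\gl$ a \emph{fractional cover} of $\B$ if $\B\sub\up\gl$. On
$[r_0,\infty)$ the function $\delta$ is decreasing and less than $0.02$, while
$r\delta(r)$ is increasing. Hence
\begin{equation}\label{gstep}
1\le g(m)\le g(m+1)\le 1.1\,g(m)\qquad(m=0,1,2,\ldots).
\end{equation}

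\medskip\noindent
\emph{The best constant.} Let $\Gamma=\Gamma(V,p)$ be the least number such
that
\begin{equation}\label{Gamma}
\Cost^*(\up\omega)\le\Gamma\,\W(\omega)\quad\text{for every weighting }\omega.
\end{equation}
The sets $S$ with $\omega_S\ge2^{-|V|}$ cover $\up\omega$, so
$\Gamma\le2^{|V|}$ is finite. Theorem~\ref{MT} says that $\Gamma\le1$. We will
prove this by bounding $\Gamma$ in terms of itself. The benefit is that any
part of $\up\gl$ having a \emph{fractional} cover much cheaper than $\gl$ can
simply be handed to \eqref{Gamma}.

\medskip\noindent
\emph{Traces.} Here is the idea, for $\gl$ with edges of size at most $r$. We
choose a random $\g$, and fractionally cover what it misses by unions of $t$
edges, with $t$ large. When an edge $S$ is added to a union $X$, only $S\sm X$
is paid for, so one step costs $\sum_S\gl_Sp^{|S\sm X|}$. This is at most
$\gl^*[X]$, where $\gl^*$ is obtained by placing weight $\gl_Sp^{|S\sm T|}$ on
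each possible \emph{trace} $T=S\cap X$ of each edge $S$. We therefore sample
$\g$ according to $\gl^*$. If $\gl^*[X]$ is small then the steps are cheap, and
if it is large then $X$ very probably contains a member of $\g$ already.

The trouble is that an edge may have $2^r$ traces, making $\gl^*$ too
expensive. The main point of the proof is that a list of $e^{o(r)}$ traces for
each edge is enough. This saving is also what lets the argument close: the
factor $g(rt)$ charged by \eqref{Gamma} for a union of $t$ edges is affordable
because $g(rt)^{1/t}$ is much smaller than $g(r)$.

Some of the ingredients have precedents. Random sampling was used by Fischer and
Person~\cite{FP1} for edges of size $\Omega(\log|V|)$. Products of fractional
covers, and passage to a residual family of smaller fractional cost, appear in
\cite{FW}. Weighing a small set by a conditional expectation recalls the
``seeds'' of Harel, Mousset and Samotij~\cite{HMS}, and the choice of $J$ in
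the proof of Claim~\ref{C2} is a variant of the usual passage to a spread link,
as in \cite{ALWZ}.

What the plan yields is the following.

\begin{theorem}\label{key}
If $r\ge r_0$ is an integer and the edges of $\gl$ have size at most $r$, then
\[
\Cost^*(\up\gl)\le(1+3\Gamma)\,r^{-3}g(r)\,\|\gl\|_p.
\]
\end{theorem}

\section{Proofs of Theorems~\ref{MT} and~\ref{eight}}\label{Deduce}

In this section we take Theorem~\ref{key} for granted.

\begin{proof}[Proof of Theorem~\ref{MT}]
Given $\gl$, let $\gl^{(r_0)}$ be its restriction to sets of size at most
$r_0$, and for $r>r_0$ let $\gl^{(r)}$ be its restriction to sets of size $r$.
Since $\sum_{r\ge r_0}r^{-2}<1$, each $U\in\up\gl$ lies in some
$\up{r^2\gl^{(r)}}$. So Theorem~\ref{key} gives
\[
\Cost^*(\up\gl)\le\sum_{r\ge r_0}\frac{1+3\Gamma}{r}\,g(r)\|\gl^{(r)}\|_p
\le\frac{1+3\Gamma}{r_0}\,\W(\gl).
\]
As $\gl$ was arbitrary, $\Gamma\le(1+3\Gamma)/r_0$. Since $\Gamma$ is finite,
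it follows that $\Gamma\le1$.
\end{proof}

For Theorem~\ref{eight} we must pay for the enormous constant $g(r_0)$. The
next lemma does this in four applications. It is due to Fang and Wang
\cite[Lemmas~1 and~2]{FW}; we state it with the constant that their argument
gives, and include the argument. Let $Z_x(\B)$ be the minimum of $\|\gl\|_x$
over fractional covers $\gl$ of $\B$.

\begin{lemma}\label{FWlemma}
Let $x,u,b>0$, and let $\eta$ be a fractional cover of $\B$ with
$\|\eta\|_x<1$ and
\begin{equation}\label{bcond}
\|\eta\|_{x+p}-\|\eta\|_x\le b\,(1-\|\eta\|_x).
\end{equation}
Then there is a $\g$ with $\Cost(\g)\le b(1+u)$ and
$Z_x(\B\sm\up\g)\le e^{-u}\|\eta\|_x$.
\end{lemma}

\noindent
(Note that both conditions on $\eta$ hold if $\|\eta\|_{x+p}\le b<1$.)

\begin{proof}
Suppose $\B\ne\emptyset$, and let $\gl$ attain $Z:=Z_x(\B)>0$. Put
$m(T)=\sum_{S\supseteq T}\gl_Sx^{|S|}$ and
$\theta=\max_{T\ne\emptyset}m(T)p^{-|T|}$. Placing weight $\gl_S\eta_R$ on
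$S\cup R$, for all $S$ and $R$, gives a fractional cover of $\B$. Sorting the
$S$'s by $T=S\cap R$, we find
\[
Z\le\sum_R\eta_R\sum_{T\sub R}m(T)x^{|R\sm T|}
\le Z\|\eta\|_x+\theta(\|\eta\|_{x+p}-\|\eta\|_x),
\]
whence $Z\le b\theta$. Let $T$ attain $\theta$ and set
$Z'=Z_x(\B\sm\up{\{T\}})$. Dropping from $\gl$ the edges containing $T$ shows
that $Z'\le Z-m(T)<Z$, so
\[
p^{|T|}=m(T)/\theta\le b(1-Z'/Z)\le b\min\{1,\log(Z/Z')\}.
\]
Put $T$ in $\g$, replace $\B$ by $\B\sm\up{\{T\}}$, and keep $\eta$. We perform
this step as long as the current $Z$ exceeds $e^{-u}\|\eta\|_x$. Each step
shrinks $\B$, so the process ends. Since initially $Z\le\|\eta\|_x$, the steps
before the last cost at most $bu$ in all, and the last costs at most $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eight}]
Let $p=q_f(\f)/8$, and let $\eta$ be a fractional cover of $\f$ with
$\|\eta\|_{8p}\le1/2$. We may assume $\eta_\emptyset=0$, since we can delete
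this weight and divide the others by $1-\eta_\emptyset$. For all integers
$k\ge1$,
\[
(5.1/8)^k-0.915\,(4.1/8)^k\le0.17
\]
(check $k\le3$ directly, and note that $(5.1/8)^4<0.17$). Hence
$\|\eta\|_{5.1p}-0.915\|\eta\|_{4.1p}\le0.085$, which is \eqref{bcond} with
$x=4.1p$ and $b=0.085$. Also $\|\eta\|_{4.1p}\le 4.1/16<0.26$.

Put $a=\exp(10^4)$, and apply Lemma~\ref{FWlemma} four times with the
parameters below. The first application is to $\f$ and $\eta$. Each later one
is to the family left uncovered so far, with the fractional cover supplied by
the preceding row.
\[
\begin{array}{c|c|c|c|c}
x&b&u&\text{cost at most}&Z_x\text{ of the remainder at most}\\ \hline
4.1p&0.085&4&0.425&0.005\\
3.1p&0.005&12&0.065&10^{-7}\\
2.1p&10^{-7}&10^4&0.002&10^{-7}/a\\
1.1p&10^{-7}/a&a&0.001&10^{-7}e^{-a}
\end{array}
\]
By \eqref{gstep}, $g(m)\le g(r_0)1.1^m\le e^a1.1^m$ for all $m$. So
Theorem~\ref{MT} covers the final remainder at cost at most $10^{-7}$. The
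total cost is less than $1/2$, and $\f$ is $p$-small.
\end{proof}

\section{Proof of Theorem~\ref{key}}\label{Main}

Fix $r$ and $\gl$ as in the theorem and write $\mu=\|\gl\|_p$. In this section
``edge'' means edge of $\gl$. We use the parameters
\[
s=\lfloor\sqrt r\rfloor,\quad D=r^{2r},\quad Q=r^{2\sqrt r},\quad
\alpha=\frac1{\log^2r},\quad \beta=e^{4r/\log r},\quad
N=\Big\lfloor\frac{\log r}{12\log\log r}\Big\rfloor,
\]
and, for $0\le i\le N$,
\[
k_i=r^{2/3}(\log r)^{3i},\qquad t_i=\lceil e^{3k_i}\rceil .
\]
Then $k_N\le r^{11/12}$ and $N\ge\log r/(13\log\log r)$. Numerical inequalities
stated without comment follow from $\log r\ge10^4$.

For $J,Y\sub V$ define
\[
H_J(Y)=\sum_{S\supseteq J}\gl_S\prod_{x\in S}\big(rp+\mathbf 1_Y(x)\big),
\qquad H(Y)=H_\emptyset(Y).
\]
This is a smoothed version of the weight of the edges between $J$ and $Y$. It
is nondecreasing in $Y$, it is positive whenever $J$ lies in an edge, and it
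satisfies
\begin{equation}\label{Hlower}
H_J(Y)\ge\sum_{J\sub S\sub Y}\gl_S,\qquad H(Y)\ge\sum_S\gl_Sp^{|S\sm Y|}.
\end{equation}
For $J$ contained in an edge, define the \emph{depth} of $x\in V$ to be
\[
h_{J,Y}(x)=\log\frac{H_J(Y)}{H_{J\cup\{x\}}(Y)}\in[0,\infty].
\]
Since edges have size at most $r$,
\begin{equation}\label{depthsum}
\sum_{x\in V}e^{-h_{J,Y}(x)}\le r.
\end{equation}

\medskip\noindent
\emph{Exceptional sets.} We first arrange that depths in $U$ can be estimated
from a single edge. Say an edge $S\sub U$ is \emph{faithful} to $U$ if
\[
H_J(U)\le Q\,H_J(S)\quad\text{for all } J\sub S\text{ with }|J|\le s+1.
\]
For such an $S$, monotonicity in $Y$ gives
\begin{equation}\label{predict}
|h_{J,U}(x)-h_{J,S}(x)|\le\log Q\le k_0/2\qquad(J\sub S,\ |J|\le s,\ x\in S).
\end{equation}
Let $\cE_1=\{U:H(U)\ge D\}$. Let $\cE_2$ be the family of those $U$ for which
the edges contained in $U$ but not faithful to it have total weight at least
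$1/2$. Set $\U=\up\gl\sm(\cE_1\cup\cE_2)$.

\medskip\noindent
\emph{The lists.} For an edge $S$, a set $J\sub S$ with $|J|\le s$, and
$0\le i\le N$, let
\[
S^{J,i}=\{x\in S:h_{J,S}(x)\le k_i\}.
\]
These sets increase with $i$. For $i<N$, call $(J,i)$ \emph{narrow} for $S$ if
$|S^{J,i+1}\sm S^{J,i}|\le r/N$. For each $S$ and $J$ there is at least one
such $i$. The list of permitted traces of $S$ is
\[
\cP(S)=\{T: S^{J,i}\sub T\sub S^{J,i+1}\text{ for some $(J,i)$ narrow for $S$}\},
\]
and $|\cP(S)|\le P:=(r+1)^sN2^{r/N}$. Define a weighting $\gl^*$ by
\[
\gl^*_T=\sum_{S:\,T\in\cP(S)}\gl_Sp^{|S\sm T|}.
\]
Then $\|\gl^*\|_p\le P\mu$, and for every $X\sub V$,
\begin{equation}\label{regstep}
\sum_{S:\,S\cap X\in\cP(S)}\gl_Sp^{|S\sm X|}\le\gl^*[X].
\end{equation}

\medskip\noindent
\emph{Sequences.} For a sequence $\sigma=(S_1,\ldots,S_t)$ of edges, put
$X_j=S_1\cup\cdots\cup S_j$ (so $X_0=\emptyset$), $X_\sigma=X_t$ and
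$\gl_\sigma=\prod_j\gl_{S_j}$. Call the index $j$ \emph{regular} if
$S_j\cap X_{j-1}\in\cP(S_j)$. For $0\le i<N$, let $\Sigma_i$ be the set of
sequences $\sigma$ of length $t_i$ that have $H(X_\sigma)<D$ and at most
$t_i/r^2$ irregular indices. Finally, set $M=r^2t_N\beta^2$.

Theorem~\ref{key} will follow from three claims.

\begin{claim}\label{C1}
Each of $\Cost^*(\cE_1)$, $\Cost^*(\cE_2)$ is at most $\Gamma r^{-3}g(r)\mu$.
\end{claim}

\begin{claim}\label{C2}
For each $U\in\U$ there is an $i<N$ with
\[
2\beta^{t_i}\sum\{\gl_\sigma:\sigma\in\Sigma_i,\ X_\sigma\sub U\}\ge1.
\]
\end{claim}

\begin{claim}\label{C3}
For each $i<N$,
\[
\sum_{\sigma\in\Sigma_i}\gl_\sigma\, p^{|X_\sigma|}e^{-M\gl^*[X_\sigma]}
\le\mu\beta^{-3t_i/2}.
\]
\end{claim}

To see that these suffice, form a random $\g$ by including each $T\sub V$
independently with probability $1-e^{-M\gl^*_T}$. Then
$\Pr(X\notin\up\g)=e^{-M\gl^*[X]}$ for each $X$, and $\E\Cost(\g)\le MP\mu$.
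Here
\[
\log(MP)\le 4r^{11/12}+\frac{8r}{\log r}+\frac{r\log2}{N}
\le\frac{11r\log\log r}{\log r},
\]
so $MP\le r^{-3}g(r)$.

Given $\g$, let $\omega$ be the weighting obtained by placing weight
$2\beta^{t_i}\gl_\sigma$ on $X_\sigma$ for each $i<N$ and each
$\sigma\in\Sigma_i$ with $X_\sigma\notin\up\g$. If $U\notin\up\g$ then no
subset of $U$ is in $\up\g$, so Claim~\ref{C2} gives $\U\sm\up\g\sub\up\omega$.
Moreover
\[
\delta(rt_i)\le\delta(\exp(r^{2/3}))=8r^{-2/3}\log r\le1/\log r,
\]
so each $\sigma\in\Sigma_i$ has $g(|X_\sigma|)\le g(rt_i)\le\beta^{t_i/4}$.
Thus Claim~\ref{C3} gives
\[
\E\W(\omega)\le\sum_{i<N}2\beta^{t_i}\beta^{t_i/4}\mu\beta^{-3t_i/2}
\le\mu\le r^{-3}g(r)\mu.
\]
By \eqref{Gamma}, every outcome satisfies
\[
\Cost^*(\up\gl)\le\Cost^*(\cE_1)+\Cost^*(\cE_2)+\Cost(\g)+\Gamma\,\W(\omega).
\]
Taking expectations and using Claim~\ref{C1} yields Theorem~\ref{key}.

\begin{proof}[Proof of Claim~\ref{C1}]
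Expanding the product in the definition of $H$ gives $H(U)=\zeta[U]$, where
$\zeta_T=\sum_{S\supseteq T}\gl_S(rp)^{|S\sm T|}$. So $\cE_1=\up{\zeta/D}$, and
the first bound follows from \eqref{Gamma} and
\[
\W(\zeta/D)\le g(r)(r+1)^r\mu/D\le r^{-3}g(r)\mu.
\]

For the second, fix an edge $S$ and $J\sub S$. For $U\supseteq S$ we have
\[
H_J(U)=\sum_{S'\supseteq J}\gl_{S'}(1+rp)^{|S'\cap S|}
\prod_{x\in S'\sm S}\big(rp+\mathbf 1_U(x)\big)
=\sum_{R\sub U\sm S}a_{S,J}(R),
\]
where the coefficients $a_{S,J}(R)\ge0$ ($R\sub V\sm S$) come from expanding
the products, and do not depend on $U$. Substituting $2p$ for each
$\mathbf 1_U(x)$ in this expansion gives
\begin{equation}\label{acost}
\sum_Ra_{S,J}(R)(2p)^{|R|}\le(1+2/r)^rH_J(S)\le e^2H_J(S).
\end{equation}
Let $\xi$ be the weighting obtained by placing weight
\[
\frac{2\gl_S\,a_{S,J}(R)}{Q\,H_J(S)}
\]
on $S\cup R$, for each edge $S$, each $J\sub S$ with $|J|\le s+1$, and each
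$R\sub V\sm S$. Then
\[
\xi[U]=\sum_{S\sub U}2\gl_S\sum_J\frac{H_J(U)}{Q\,H_J(S)},
\]
and the inner sum exceeds $1$ when $S$ is not faithful to $U$. Hence
$\cE_2\sub\up\xi$. By \eqref{gstep}, $g(|S\cup R|)\le2^{|R|}g(r)$, so
\eqref{acost} gives
\[
\W(\xi)\le2e^2(r+1)^{s+1}Q^{-1}g(r)\mu\le r^{-3}g(r)\mu,
\]
and we again apply \eqref{Gamma}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{C2}]
Fix $U\in\U$. The edges faithful to $U$ have total weight at least $1/2$.
Normalizing $\gl$ on them gives a probability measure $\nu$ with $\nu\le2\gl$.
Write $d(J)=\nu(\{S:S\supseteq J\})$, and note that $H_J(U)\ge d(J)/2$ by
\eqref{Hlower}.

We first find a $J$ such that each deep vertex lies in few of the edges through
$J$. Among the sets with $d(J)>0$, let $J$ maximize
\[
\Phi(J)=\log d(J)-\alpha\log H_J(U)-\sqrt r\,|J|.
\]
Since $H(U)<D$,
\[
-\frac{2r}{\log r}\le\Phi(\emptyset)\le\Phi(J)
\le(1-\alpha)\log d(J)+\alpha\log2-\sqrt r\,|J|.
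\]
It follows that
\begin{equation}\label{Jsmall}
|J|\le s\quad\text{and}\quad d(J)\ge e^{-3r/\log r}.
\end{equation}
Comparing $\Phi(J\cup\{x\})$ with $\Phi(J)$ shows that, for every $x\in V$,
\begin{equation}\label{light}
d(J\cup\{x\})/d(J)\le\exp[\sqrt r-\alpha h_{J,U}(x)].
\end{equation}
(This is trivial if $x\in J$ or $d(J\cup\{x\})=0$.)

Next choose $i<N$ so that the event
$\{S\supseteq J\text{ and }(J,i)\text{ is narrow for }S\}$ has
$\nu$-probability at least $d(J)/N$, and let $\nu'$ be $\nu$ conditioned on
this event. By \eqref{Jsmall},
\begin{equation}\label{dominate}
\nu'\le 2Ne^{3r/\log r}\gl\le\beta\gl.
\end{equation}
Write $k=k_i$ and $t=t_i$, and set
\[
A=\{x:h_{J,U}(x)\le2k\},\qquad B=\{x:h_{J,U}(x)\ge k_{i+1}/2\}.
\]
By \eqref{depthsum}, $|A|\le re^{2k}\le t/r^2$. Since
$\alpha k_{i+1}=k\log r$, \eqref{light} gives
\begin{equation}\label{Blight}
\nu'(\{S:x\in S\})\le N\exp[\sqrt r-(k\log r)/2]\le e^{-7k}\qquad(x\in B).
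\end{equation}
By \eqref{predict}, every $S$ in the support of $\nu'$ satisfies
\begin{equation}\label{AB}
S^{J,i}\sub A\quad\text{and}\quad S\sm S^{J,i+1}\sub B.
\end{equation}

Now let $\sigma=(S_1,\ldots,S_t)$ consist of independent samples from $\nu'$.
By \eqref{Blight}, the probability that two of its terms share a vertex of $B$
is at most $\binom t2re^{-7k}\le1/2$. Suppose no two do. Then \eqref{AB} gives
$S_j\cap X_{j-1}\sub S_j^{J,i+1}$ for every $j$. It also gives
$S_j^{J,i}\sub S_j\cap X_{j-1}$, unless $S_j$ contains a vertex of
$A\sm X_{j-1}$, which happens for at most $|A|$ indices $j$. As $(J,i)$ is
narrow for each $S_j$, at most $t/r^2$ indices are irregular. Finally
$X_\sigma\sub U$, so $H(X_\sigma)\le H(U)<D$.

Thus with probability at least $1/2$ we have $\sigma\in\Sigma_i$ and
$X_\sigma\sub U$. By \eqref{dominate}, each particular sequence $\sigma$ has
probability at most $\beta^t\gl_\sigma$, and the claim follows.
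\end{proof}

\begin{proof}[Proof of Claim~\ref{C3}]
Write $t=t_i$. We use the factorization
\[
\gl_\sigma\, p^{|X_\sigma|}=\prod_{j=1}^t\gl_{S_j}p^{|S_j\sm X_{j-1}|}
\]
and sum over $S_t,S_{t-1},\ldots,S_1$ in turn. The sum over $S_1$ contributes
at most $\mu$. For $\sigma\in\Sigma_i$ we have $H(X_{j-1})<D$ for all $j$, so
by \eqref{Hlower} each of the other sums contributes at most $D$. Hence the
sequences with $\gl^*[X_\sigma]>\beta^{-2}$ contribute at most
\[
\mu D^te^{-M/\beta^2}\le\mu\exp[2rt\log r-r^2t]\le\mu\beta^{-2t}
\]
to the sum in the claim.

The remaining sequences have $\gl^*[X_{j-1}]\le\beta^{-2}$ for all $j$. For
these, first specify the set of irregular indices, in at most $2^t$ ways. By
\eqref{regstep}, the sum over $S_j$ for a regular $j\ge2$ contributes at most
$\beta^{-2}$. So these sequences contribute at most
\[
\mu\,2^tD^{t/r^2}\beta^{-2(t-1-t/r^2)}\le\mu(2e)^t\beta^{-1.9t}.
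\]
The two bounds add up to at most $\mu\beta^{-3t/2}$.
\end{proof}

\section{Proof of Theorem~\ref{lower}}\label{Example}

In the example each edge has $2^h$ relevant traces. The fractional cover pays
for the edge just once, while an integral cover must in effect pay for each
trace.

Let $m=h+2$, $n=hm+1$, $p=1/n$ and $K=2^{m-1}=2^{h+1}$. A \emph{cell} is a set
of $n$ points, a \emph{block} is a disjoint union of $m$ cells, and a
\emph{gadget} is a disjoint union of $K$ blocks. Let $V_0$ be a disjoint union
of $2h$ gadgets, grouped into $h$ pairs. An edge is formed by choosing one
block from each gadget, and one point from each cell of each chosen block.
There are $(Kn^m)^{2h}$ edges, each of size $2hm=r$. Let $\gl^0$ give each of
them weight $2^{1-h}K^{-2h}$, so that $\|\gl^0\|_p=2^{1-h}$.

\begin{claim}\label{C4}
On the ground set $V_0$ we have $\Cost^*(\up{\gl^0})>1/8$.
\end{claim}

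This gives the theorem. Indeed, let $V$ consist of four disjoint copies of
$V_0$, let $\gl$ agree with $\gl^0$ on each copy (and vanish elsewhere), and
let $\f=\up\gl$. Then $\|\gl\|_p=2^{3-h}$. A cover of $\f$ either contains
$\emptyset$ or contains disjoint covers of the four copies of $\up{\gl^0}$, and
in both cases it costs more than $1/2$.

\begin{proof}[Proof of Claim~\ref{C4}]
We define random sets $A,B\sub V_0$, all choices being uniform and independent.
In each pair, select one of the two gadgets. In each selected gadget, choose
one block, and put two points from each of its cells into $A$. In each
unselected gadget, put one point from every cell into $B$.

The set $A\cup B$ contains $(2^mK)^h=2^hK^{2h}$ edges, so $\gl^0[A\cup B]=2$.
Each point of $B$ lies in a $1/K$ fraction of these edges. Therefore
\begin{equation}\label{robust}
(A\cup B)\sm R\in\up{\gl^0}\quad\text{whenever } R\sub B\text{ and }|R|\le K/2=2^h.
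\end{equation}

We next show that every $T\sub V_0$ satisfies
\begin{equation}\label{spread}
\Pr(T\sub A)\le e\,p^{|T|},\qquad \Pr(T\sub A\cup B)\le e\,2^hp^{|T|}.
\end{equation}
Put $\kappa=(n/(n-1))^m$. A random $2$-subset of a cell contains a given
$j$-subset with probability at most $2p^jn/(n-1)$. So, conditioned on a gadget
being selected, a given subset $T'$ of it lies in $A$ with probability at most
$2\kappa p^{|T'|}$. (For $T'\ne\emptyset$ the right block must be chosen, and
$2^m/K=2$.) Conditioned on the gadget not being selected, $T'$ lies in $B$ with
probability at most $p^{|T'|}$.

Thus for $T$ contained in a single pair of gadgets we have
$\Pr(T\sub A\cup B)\le2\kappa p^{|T|}$. We also have
$\Pr(T\sub A)\le\kappa p^{|T|}$, since for nonempty $T$ this event requires a
particular gadget to be selected. The pairs are independent and
$\kappa^h\le e$, so \eqref{spread} follows.

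Now suppose $\Cost(\g)\le1/8$. By \eqref{spread} and Markov's inequality, each
of the events
\[
\{A\text{ contains a member of }\g\},\qquad
\{A\cup B\text{ contains more than $2^h$ members of }\g\}
\]
has probability at most $e/8<1/2$. Fix an outcome in which neither occurs. Each
member of $\g$ contained in $A\cup B$ then meets $B$, and we delete one point
of $B$ from each of them. What is left of $A\cup B$ contains no member of $\g$,
and by \eqref{robust} it belongs to $\up{\gl^0}$. So $\g$ does not cover
$\up{\gl^0}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALWZ}
R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang, \emph{Improved bounds for the
sunflower lemma}, Ann. of Math. \textbf{194} (2021), 795--815.

\bibitem{DK}
B.~DeMarco and J.~Kahn, \emph{Note on a problem of M.~Talagrand}, Random
Structures Algorithms \textbf{47} (2015), 663--668.

\bibitem{DKP}
Q.~Dubroff, J.~Kahn and J.~Park, \emph{Note on a conjecture of Talagrand:
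expectation thresholds vs.\ fractional expectation thresholds},
arXiv:2412.00917.

\bibitem{FW}
X.~Fang and T.~Wang, \emph{A log-star comparison between expectation threshold
and fractional expectation threshold}, arXiv:2609.30680.

\bibitem{FP1}
T.~Fischer and Y.~Person, \emph{Some results on fractional vs.\ expectation
thresholds}, Electron. J. Combin. \textbf{32}(3) (2025), P3.39.

\bibitem{FP2}
T.~Fischer and Y.~Person, \emph{Fractional vs.\ expectation thresholds: an
exposition of a variation of OpenAI's proof of Talagrand's conjecture},
arXiv:2612.46441.

\bibitem{FKNP}
K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, \emph{Thresholds versus
fractional expectation-thresholds}, Ann. of Math. \textbf{194} (2021),
475--495.

\bibitem{FKP}
K.~Frankston, J.~Kahn and J.~Park, \emph{On a problem of M.~Talagrand}, Random
Structures Algorithms \textbf{61} (2022), 710--723.

\bibitem{HMS}
M.~Harel, F.~Mousset and W.~Samotij, \emph{Upper tails via high moments and
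entropic stability}, Duke Math. J. \textbf{171} (2022), 2089--2192.

\bibitem{OAI}
OpenAI, \emph{Integral and fractional expectation thresholds are equivalent},
preprint dated September 23, 2026, \texttt{github.com/openai/math}.

\bibitem{Park}
J.~Park, \emph{A dimension-free comparison between expectation thresholds and
fractional expectation thresholds}, arXiv:2609.14681.

\bibitem{PP}
J.~Park and H.~T.~Pham, \emph{A proof of the Kahn--Kalai conjecture}, J. Amer.
Math. Soc. \textbf{37} (2024), 235--243.

\bibitem{Pham}
H.~T.~Pham, \emph{A sharp version of Talagrand's selector process conjecture,
with applications to rounding fractional covers and Bernoulli Sudakov
minoration}, arXiv:2412.03540.

\bibitem{Talagrand}
M.~Talagrand, \emph{Are many small sets explicitly small?}, Proceedings of the
42nd ACM Symposium on Theory of Computing (2010), 13--36.

\end{thebibliography}

\end{document}
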